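\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cv}{\operatorname{cap}_{\mathrm{var}}}
\newcommand{\Pn}{\mathcal{P}^n}
\newcommand{\A}{\mathbf{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Red}{\mathcal{R}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essliminf}{ess\,lim\,inf}

\begin{document}

\title[Removable sets for continuous solutions]{Removable sets for continuous solutions of the parabolic $p$-Laplace equation}
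\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed sets that are removable for continuous solutions of the parabolic $p$-Laplace equation, for every $1<p<\infty$. They are exactly the closed sets that split into a set of zero parabolic capacity and a set of $\sigma$-finite $n$-dimensional parabolic Hausdorff measure. The proof rests on a structure theorem for the jumps of supercaloric functions and on a convergence theorem of Cartan type. As an application, we characterize by a rectifiability condition the sets of $\sigma$-finite measure in the critical dimension that are removable for bounded solutions.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with removable singularities for the equation
\begin{equation}\label{eq:pde}
\partial_t u-\Div\big(|\nabla u|^{p-2}\nabla u\big)=0,\qquad 1<p<\infty .
\end{equation}
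Removability for bounded solutions is governed by a capacity, and removability for H\"older continuous solutions by a Hausdorff measure. For solutions that are merely continuous, capacity is too fine a gauge: a time slice has positive capacity, and yet it is removable. Our aim is to solve the removability problem for this class. It turns out that capacity and Hausdorff measure together give the complete answer, and that the answer has the same form for all $p$.

Throughout, $1<p<\infty$, $0<T<\infty$, and $\Omega\subset\R^n$ is a bounded open set whose complement is uniformly $p$-fat in the sense of \cite[Definition 2.9]{MS}, for instance a ball. We write $\Omega_T=\Omega\times(0,T)$ and denote by $\cv$ the variational capacity of Moring and Scheven \cite{MS}, which is recalled in Section~\ref{sec:prelim}. By $\mathcal P^s$ we denote the $s$-dimensional Hausdorff measure of the metric
$$
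d_p\big((x,t),(y,\tau)\big)=\max\big\{|x-y|,|t-\tau|^{\frac1p}\big\}.
$$

\subsection*{Removability results in the literature}

Parabolic capacities were developed in \cite{Pierre} for the heat equation and in \cite{DPP,KKKP,AKP} for equations of type \eqref{eq:pde}. Closed sets of zero capacity are removable for bounded solutions, and compact sets of positive capacity are not. This is due to Avelin and Saari \cite{AS} for $p>2$ and to Moring and Scheven \cite{MS} in the full range. The latter paper also proves that
\begin{equation}\label{eq:MS}
\Pn(E)=0\quad\Longrightarrow\quad\cv(E,\Omega_T)=0\quad\Longrightarrow\quad\mathcal P^s(E)=0\ \text{ for all }s>n .
\end{equation}
For the heat equation, see \cite{TW} for related comparisons. Removable sets for H\"older continuous solutions were studied in \cite{KZ} in the elliptic case and in \cite{KMN,BESS} in the degenerate parabolic case.

For $p=2$, linear potential theory identifies the closed sets that are removable for continuous solutions with the closed semipolar sets, and sets of finite $\Pn$-measure are semipolar, see \cite{BH,HN}. That theory depends on adding and subtracting potentials. We are not aware of any characterization in the literature for $p\ne2$. Recently, Avelin and Parviainen \cite{AP} proved a Wiener criterion for $p>\frac{2n}{n+1}$, $p\neq 2$. We do not use their pointwise estimates, and our results need no lower bound on $p$.

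\subsection*{Removable sets for continuous solutions}

We call a compact set $\Gamma\subset\R^{n+1}$ a \emph{flat graph} if
$$
|t-s|\le|x-y|^p\qquad\text{for all }(x,t),(y,s)\in\Gamma .
$$
Such a set has the form $\{(x,h(x)):x\in A\}$ with a compact base $A\subset\R^n$. The projection of $(\Gamma,d_p)$ onto $A$ is an isometry, so that $\Pn$ on $\Gamma$ is a constant multiple of Lebesgue measure on $A$. For $p=2$ these sets are horizontal Lipschitz graphs in the sense of \cite{Mattila}. They need not be covered by countably many time slices, not even up to a set of zero capacity, see Remark~\ref{rem:example}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $E\subset\Omega_T$ be relatively closed. The following are equivalent.
\begin{enumerate}[(i)]
\item Every $u\in C(\Omega_T)$ that is a weak solution in $\Omega_T\setminus E$ is a weak solution in $\Omega_T$.
\item There is a set $S$ of $\sigma$-finite $\Pn$-measure with $\cv(E\setminus S,\Omega_T)=0$.
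\item There are flat graphs $\Gamma_i$, $i\in\N$, with $\cv\big(E\setminus\bigcup_{i}\Gamma_i,\Omega_T\big)=0$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:removability}. The implication from (ii) to (i) follows the obstacle method of \cite{KZ,KMN,BESS}. The substance of the theorem is the construction of a continuous solution with a genuine singularity whenever (iii) fails. We start from a balayage that disregards the sets described in (iii), in the spirit of the essential base of \cite{BH}. This function is only lower semicontinuous. In Lemma~\ref{lem:staircase} we reduce its discontinuities by taking maxima of shifted obstacles, an operation which replaces the averaging of potentials that is available in the linear theory.

\subsection*{Capacity in the critical dimension}

The implications \eqref{eq:MS} give no information on sets of positive and finite $\Pn$-measure. The next result decides this case. It is a counterpart for \eqref{eq:pde} of David's theorem on analytic capacity \cite{David}, and it is proved in Section~\ref{sec:critical}.

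\begin{theorem}\label{thm:critical}
Let $E\subset\Omega_T$ be any set of $\sigma$-finite $\Pn$-measure. Then
$$
\cv(E,\Omega_T)=0\quad\Longleftrightarrow\quad\Pn(E\cap\Gamma)=0\ \text{ for every flat graph }\Gamma .
$$
If $E$ is relatively closed, these conditions hold if and only if every bounded weak solution in $\Omega_T\setminus E$ agrees a.e.\ with a weak solution in $\Omega_T$.
\end{theorem}

\subsection*{Fine properties of supercaloric functions}

Both theorems are derived from two results on supercaloric functions. For $z=(x,t)$ we write
$$
Q_r^-(z)=B_r(x)\times(t-r^p,t),\qquad Q_r^+(z)=B_r(x)\times(t,t+r^p),
$$
and $Q_r(z)=B_r(x)\times(t-r^p,t+r^p)$. For a supercaloric function $v$ we consider the points $z$ at which there is a number $v^+(z)$ with
\begin{equation}\label{eq:traces}
\lim_{r\to0}\bigg(\fint_{Q_r^-(z)}|v-v(z)|\dd x\dd t+\fint_{Q_r^+(z)}|v-v^+(z)|\dd x\dd t\bigg)=0 .
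\end{equation}
By lower semicontinuity, $v^+(z)\ge v(z)$. If equality holds we call $z$ a \emph{Lebesgue point} of $v$. The points with $v^+(z)>v(z)$ form the \emph{jump set} $J_v$.

\begin{theorem}\label{thm:structure}
Let $v$ be a locally bounded supercaloric function in an open set $U\subset\R^{n+1}$, with Riesz measure $\mu_v$.
\begin{enumerate}[(i)]
\item Property \eqref{eq:traces} holds at $\Pn$-a.e.\ point of $U$.
\item The set $J_v$ is contained in a countable union of flat graphs.
\item If $S\subset U$ has $\sigma$-finite $\Pn$-measure, then $\mu_v(S\setminus J_v)=0$. For every flat graph $\Gamma=\{(x,h(x)):x\in A\}\subset U$ we have
$$
\mu_v(\Gamma)=\int_A(v^+-v)(x,h(x))\dd x .
$$
\end{enumerate}
\end{theorem}

This is an analogue of the Federer--Vol'pert theorem for functions of bounded variation \cite{AFP}. We prove it in Section~\ref{sec:jump}. The idea of classifying blow-ups with the help of a second balance law comes from the theory of conservation laws \cite{DOW}, and the proof of (ii) is modelled on \cite{DN}.

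In elliptic potential theory, the limit of a decreasing sequence of superharmonic functions agrees with its regularization outside a set of zero capacity \cite{HKM}. For \eqref{eq:pde} the two agree almost everywhere \cite{LP}, and the functions $\chi_{\{t>t_o-1/j\}}$ show that they can differ on a set of positive capacity. In Section~\ref{sec:convergence} we show that jumps are the only obstruction.

\begin{theorem}\label{thm:convergence}
Let $(v_j)$ be a decreasing and locally uniformly bounded sequence of supercaloric functions in $\Omega_T$. Let $\tilde v$ be its pointwise limit and $v=\tilde v_*$ the regularization defined in \eqref{eq:star}. Then $v$ is supercaloric, $v\le\tilde v$, and
$$
\cv\big(\{v<\tilde v\}\setminus J_v,\Omega_T\big)=0 .
$$
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

We abbreviate $\A(\xi)=|\xi|^{p-2}\xi$ and $p'=\frac p{p-1}$. Unless stated otherwise, $c$ denotes a constant depending only on $n$ and $p$. Radon measures are regarded as outer measures.

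\subsection{Weak supersolutions and supercaloric functions}

Let $U\subset\R^{n+1}$ be open. A function $v$ with $v,\nabla v\in L^p_{\mathrm{loc}}(U)$ is a \emph{weak supersolution} in $U$ if there is a nonnegative Radon measure $\mu_v$, its \emph{Riesz measure}, with
\begin{equation}\label{eq:riesz}
\iint_U-v\,\partial_t\phi+\A(\nabla v)\cdot\nabla\phi\dd x\dd t=\int_U\phi\dd\mu_v\qquad\text{for all }\phi\in C_0^\infty(U).
\end{equation}
It is a \emph{weak solution} if $\mu_v=0$. A function $v\colon U\to(-\infty,\infty]$ is \emph{supercaloric} if it is lower semicontinuous, finite on a dense set, and obeys the comparison principle with continuous weak solutions on all cylinders compactly contained in $U$, see \cite[Definition 2.6]{MS}. This class is closed under addition of constants, finite minima and bounded increasing limits. We set
\begin{equation}\label{eq:star}
v_*(x,t)=\essliminf_{(y,s)\to(x,t),\ s<t}v(y,s).
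\end{equation}
The following facts are contained in \cite[Lemmas 2.2, 2.4, 2.13 and 2.14]{MS}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item A locally bounded supercaloric function $v$ is a weak supersolution, and $v=v_*$ everywhere.
\item If $v$ is a locally bounded weak supersolution, then $v_*$ is supercaloric and $v_*=v$ a.e.
\item If locally uniformly bounded weak supersolutions $v_j$ converge a.e.\ to $v$, then $v$ is a weak supersolution and $\mu_{v_j}\to\mu_v$ weakly.
\end{enumerate}
\end{lemma}

By (i), an inequality between two locally bounded supercaloric functions holds everywhere as soon as it holds a.e. We also obtain a statement of Fatou type.

\begin{lemma}\label{lem:fatou}
If uniformly bounded supercaloric functions $v_j$ converge a.e.\ to $v$, then $v_*\le\liminf_{j}v_j$ everywhere.
\end{lemma}

\begin{proof}
The function $g_k=\inf_{j\ge k}v_j$ is a decreasing limit of finite minima, and hence a weak supersolution. Thus $(g_k)_*$ is supercaloric, and $(g_k)_*\le v_j$ for $j\ge k$. The increasing limit $g=\lim_k(g_k)_*$ is supercaloric and equals $v$ a.e. Therefore $v_*=g_*=g\le\liminf_jv_j$.
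\end{proof}

\begin{lemma}\label{lem:obstacle}
Let $Q$ be $\Omega_T$ or a cylinder $B\times(t_1,t_2)$ over a ball, and let $\psi\in C(\overline Q)$. There is a smallest supercaloric function $v\ge\psi$ in $Q$. It belongs to $C(\overline Q)$ and equals $\psi$ on the parabolic boundary $\partial_pQ$. If $\psi$ is a weak solution in an open set $W\subset Q$, then so is $v$.
\end{lemma}

\begin{proof}
All claims but the last are part of \cite[Proposition 2.12]{MS}. Let $Q'\Subset W$ be a cylinder over a ball, and let $h\in C(\overline{Q'})$ be the weak solution with $h=v$ on $\partial_pQ'$, see \cite{KL,BBGP}. By comparison, $\psi\le h\le v$ in $Q'$. The Poisson modification of $v$, obtained by replacing $v$ with $h$ in $Q'$ and on its top, is supercaloric and lies above $\psi$. Minimality gives $v=h$ in $Q'$.
\end{proof}

\subsection{Capacity and balayage}

Let $D$ be $\Omega$ or a ball, let $0<\tau\le\infty$, and put $D_\tau=D\times(0,\tau)$. We equip $\V(D_\tau)=L^p(0,\tau;W^{1,p}_0(D))$ with the norm $\|\nabla\,\cdot\,\|_{L^p}$, denote its dual by $\V'(D_\tau)$, and write
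$$
\|\varphi\|_{\W(D_\tau)}=\|\varphi\|_{\V(D_\tau)}^p+\|\partial_t\varphi\|_{\V'(D_\tau)}^{p'}+\sup_{0<t<\tau}\int_D\varphi^2\dd x .
$$
Following \cite[Definition 3.5]{MS}, the capacity of a compact set $K\subset D_\tau$ is
$$
\cv(K,D_\tau)=\inf\big\{\|\varphi\|_{\W(D_\tau)}:\varphi\in C_0^\infty(D\times\R),\ \varphi\ge\chi_K\big\}.
$$
The capacity of an open set is the supremum over its compact subsets, and that of an arbitrary set is the infimum over its open supersets. This is consistent on compact sets, and countable unions of sets of zero capacity have zero capacity \cite[Lemmas 3.10 and 3.11]{MS}. Every set of zero capacity lies in a $G_\delta$-set of zero capacity.

The \emph{balayage} $\widehat R_K$ of a compact set $K\subset D_\infty$ is the lower semicontinuous regularization of the infimum of all supercaloric functions above $\chi_K$ in $D_\infty$. It increases with $K$. We quote \cite[Theorem 1.1, Lemmas 2.16, 2.17 and 3.2]{MS}.

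\begin{lemma}\label{lem:balayage}
The function $\widehat R_K$ is supercaloric, takes values in $[0,1]$, is a weak solution in $D_\infty\setminus K$, and belongs to $\V(D_\tau)$ for every $\tau<\infty$. If $K\subset D_\tau$ with $0<\tau\le\infty$, then
$$
c_o^{-1}\cv(K,D_\tau)\le\mu_{\widehat R_K}(K)\le c_o\cv(K,D_\tau).
$$
When $D$ is a ball, $c_o$ depends only on $n$ and $p$.
\end{lemma}

\begin{lemma}\label{lem:local}
Let $B\Subset\Omega$ be a ball and $S\Subset B\times(0,T)$. If $\cv(S,B_\infty)=0$, then $\cv(S,\Omega_T)=0$.
\end{lemma}

\begin{proof}
Choose $\zeta\in C_0^\infty(B,[0,1])$, regarded as a function of $(x,t)$, which equals $1$ in a neighborhood of $\overline S$. By Poincar\'e's inequality, multiplication by $\zeta$ is bounded from $\V(B_\infty)$ to $\V(\Omega_T)$ and from $\V(\Omega_T)$ to $\V(B_\infty)$. By duality, $\|\zeta\varphi\|_{\W(\Omega_T)}\le C\|\varphi\|_{\W(B_\infty)}$ for all $\varphi\in C_0^\infty(B\times\R)$. Hence $\cv(K,\Omega_T)\le C\cv(K,B_\infty)$ for all compact sets $K$ in a fixed neighborhood of $\overline S$, and the claim follows.
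\end{proof}

\subsection{Densities}

The cylinders $Q_r(z)$ are the balls of $d_p$. For a Radon measure $\lambda$ on an open set we define
$$
\Theta(\lambda,z)=\limsup_{r\to0}r^{-n}\lambda(Q_r(z)).
$$
The density theorems in metric spaces \cite[2.10.19]{Federer} state that for every set $A$ and every $s>0$,
\begin{align}
\Theta(\lambda,\cdot)\ge s\text{ on }A\quad&\Longrightarrow\quad s\,\Pn(A)\le c\,\lambda(A),\label{eq:density-lower}\\
\Theta(\lambda,\cdot)\le s\text{ on }A\quad&\Longrightarrow\quad\lambda(A)\le c\,s\,\Pn(A).\label{eq:density-upper}
\end{align}
In particular,
\begin{equation}\label{eq:density-null}
\lambda(A)=0\quad\Longrightarrow\quad\Theta(\lambda,z)=0\ \text{ for $\Pn$-a.e. }z\in A .
\end{equation}

\subsection{Riesz measures}

The next lemma gives a meaning to the product of a supersolution with its own Riesz measure.

\begin{lemma}\label{lem:identity}
Let $v$ be a locally bounded weak supersolution in $U$. There is a locally bounded Borel function $\bar v$ such that
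\begin{equation}\label{eq:identity}
\iint_U-\tfrac12v^2\partial_t\phi+v\,\A(\nabla v)\cdot\nabla\phi+|\nabla v|^p\phi\dd x\dd t=\int_U\bar v\,\phi\dd\mu_v
\end{equation}
for all $\phi\in C_0^\infty(U)$. It has the following properties.
\begin{enumerate}[(i)]
\item If $v\le M$ in $U$, then $\bar v\le M$ holds $\mu_v$-a.e.
\item If $v\ge0$ and $\fint_{Q_r(z)}v\dd x\dd t\le\eps$ for all $r\le r_o$ and all $z$ in a compact set $F\subset U$, then $\bar v\le c\,\eps$ holds $\mu_v$-a.e.\ on $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta\in C_0^\infty(Q_1(0))$ be an even, nonnegative kernel of integral one. Put $\eta_r(x,t)=r^{-n-p}\eta(x/r,t/r^p)$ and $v_r=\eta_r*v$. Testing \eqref{eq:riesz} with $\eta_r*(v_r\phi)$ gives
$$
\iint_U-\tfrac12v_r^2\partial_t\phi+\big(\eta_r*\A(\nabla v)\big)\cdot\nabla(v_r\phi)\dd x\dd t=\int_U\eta_r*(v_r\phi)\dd\mu_v .
$$
As $r\to0$, the left hand side tends to that of \eqref{eq:identity}, while $\eta_r*(v_r\phi)-\phi\,(\eta_r*v_r)\to0$ uniformly. Along a sequence $r\to0$, the locally bounded functions $\eta_r*v_r$ converge weakly-$*$ in $L^\infty(K,\mu_v)$ for every compact $K\subset U$. We let $\bar v$ be their limit. This proves \eqref{eq:identity} and (i). Since $\eta_r*\eta_r\le c\,r^{-n-p}\chi_{Q_{2r}(0)}$, we also obtain (ii).
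\end{proof}

\begin{lemma}\label{lem:null}
Let $v$ be a locally bounded weak supersolution in $U$.
\begin{enumerate}[(i)]
\item The function $\Theta(\mu_v,\cdot)$ is locally bounded, and it vanishes at every point of continuity of $v$.
\item If $N\subset U\subset\Omega_T$ and $\cv(N,\Omega_T)=0$, then $\mu_v(N)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be the oscillation of $v$ in $Q_{4r}(z)\Subset U$. After subtracting a constant we have $-\omega\le v\le0$, and hence $\bar v\le0$, in this cylinder. We use \eqref{eq:identity} with the $p$-th power of a standard cutoff function. Young's inequality gives
$$
\iint_{Q_{2r}(z)}|\nabla v|^p\dd x\dd t\le c\,(\omega^2+\omega^p)\,r^n .
$$
A cutoff function in \eqref{eq:riesz} and H\"older's inequality now yield
$$
\mu_v(Q_r(z))\le c\,\big(\omega+(\omega^2+\omega^p)^{\frac1{p'}}\big)r^n,
$$
which implies (i).

For (ii) we may assume that $N$ is a Borel set, and then that it is compact. Take $\varphi_j\in C_0^\infty(\Omega\times\R)$ with $\varphi_j\ge\chi_N$ and $\|\varphi_j\|_{\W(\Omega_T)}\to0$, and $\zeta\in C_0^\infty(U)$ with $\zeta\ge\chi_N$. Then
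$$
\mu_v(N)\le\iint_U-v\zeta\,\partial_t\varphi_j-v\varphi_j\partial_t\zeta+\A(\nabla v)\cdot\nabla(\zeta\varphi_j)\dd x\dd t .
$$
The right hand side tends to zero, since $v\zeta\in\V(\Omega_T)$, $\partial_t\varphi_j\to0$ in $\V'(\Omega_T)$ and $\varphi_j\to0$ in $\V(\Omega_T)$.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $B$ be a ball and $w$ a bounded weak supersolution in $B_\infty$ whose Riesz measure has compact support. Suppose that $w\in\V(B_\tau)$ for every $\tau<\infty$ and that $w=0$ for $t\le t_1$, where $t_1>0$. Then
$$
\iint_{B_\infty}|\nabla w|^p\dd x\dd t\le\int_{B_\infty}\bar w\dd\mu_w .
$$
\end{lemma}

\begin{proof}
We insert $\phi=\zeta_k(x)\xi(t)$ in \eqref{eq:identity}. Here $\xi\in C_0^\infty((0,\infty),[0,1])$ equals $1$ on $[t_1,\tau]$ for a large $\tau$ and is nonincreasing afterwards. The function $\zeta_k\in C_0^\infty(B,[0,1])$ equals $1$ where $\dist(x,\partial B)\ge\frac1k$, and $|\nabla\zeta_k|\le ck$. The first term in \eqref{eq:identity} is nonnegative. The second tends to zero as $k\to\infty$, because $w/\dist(x,\partial B)$ is $p$-integrable on bounded time intervals by Hardy's inequality. We conclude by letting $\tau\to\infty$.
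\end{proof}

\section{The jump set of a supercaloric function}\label{sec:jump}

In this section $v$ is a locally bounded supercaloric function in $U$, $\mu=\mu_v$, and $\bar v$ is the function from Lemma~\ref{lem:identity}. We first single out the points at which we blow up.

\begin{lemma}\label{lem:good}
For $\Pn$-a.e.\ $z_o\in U$ we have
\begin{equation}\label{eq:good}
\lim_{r\to0}r^{-n}\bigg(\iint_{Q_r(z_o)}|\nabla v|^p\dd x\dd t+\int_{Q_r(z_o)}|\bar v-\bar v(z_o)|\dd\mu\bigg)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=|\nabla v|^p\dd x\dd t$, let $C\subset U$ be compact and let $s>0$. By \eqref{eq:density-lower}, the set $A=C\cap\{\Theta(\lambda,\cdot)\ge s\}$ has finite $\Pn$-measure. Hence it has Lebesgue measure zero. Thus $\lambda(A)=0$, and \eqref{eq:density-lower} gives $\Pn(A)=0$. This settles the first term.

For $a\in\mathbb Q$ and $k\in\N$, put $A_{a,k}=\{|\bar v-a|<\frac1k\}$. By \eqref{eq:density-null}, we have $\mu(Q_r(z_o)\setminus A_{a,k})=o(r^n)$ for $\Pn$-a.e.\ $z_o\in A_{a,k}$. At such a point the upper limit of the second term is at most $\frac2k\Theta(\mu,z_o)$, and $\Theta(\mu,z_o)$ is finite by Lemma~\ref{lem:null}. For each $k$ the sets $A_{a,k}$ cover $U$, so the claim follows.
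\end{proof}

For $z_o=(x_o,t_o)\in U$ we consider the rescaled functions
$$
v^r(x,t)=v(x_o+rx,t_o+r^pt).
$$
They are supercaloric, and their Riesz measures $\mu^r$ satisfy $\mu^r(Q_\rho(0))=r^{-n}\mu(Q_{\rho r}(z_o))$. A \emph{blow-up} at $z_o$ is a limit of $v^{r_j}$ in $L^1_{\mathrm{loc}}(\R^{n+1})$ along a sequence $r_j\to0$.

\begin{lemma}\label{lem:blowup}
Let $z_o$ satisfy \eqref{eq:good}, and put $\gamma=2\big(\bar v(z_o)-v(z_o)\big)_+$. Every sequence $r_j\to0$ has a subsequence along which $v^{r_j}$ converges to a blow-up. Every blow-up has the form
\begin{equation}\label{eq:step}
v(z_o)+\gamma\chi_{\{t>\tau\}}\qquad\text{for some }\tau\in[0,\infty].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:good}, $\nabla v^r\to0$ in $L^p_{\mathrm{loc}}(\R^{n+1})$. Fix $\zeta\in C_0^\infty(B_1(0))$ with $\zeta\ge0$ and $\int\zeta\dd x=1$, and set $a_r(t)=\int v^r(x,t)\zeta(x)\dd x$. Poincar\'e's inequality on time slices shows that $v^r-a_r\to0$ in $L^p_{\mathrm{loc}}(\R^{n+1})$. By \eqref{eq:riesz},
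$$
a_r'\ge-\int\A(\nabla v^r)\cdot\nabla\zeta\dd x
$$
in the sense of distributions, and the right hand side tends to zero in $L^1_{\mathrm{loc}}(\R)$. Helly's selection theorem now gives the first claim. It also shows that every blow-up is a bounded nondecreasing function $f=f(t)$.

Let $v^{r_j}\to f$, where we may assume that the convergence also holds a.e. Lower semicontinuity of $v$ gives $f\ge v(z_o)$. On the other hand, Lemma~\ref{lem:fatou} at the origin gives $f(0-)\le\liminf_jv^{r_j}(0,0)=v(z_o)$. Thus $f=v(z_o)$ for $t<0$.

Next we rescale \eqref{eq:identity} and subtract $\bar v(z_o)$ times the rescaled form of \eqref{eq:riesz}. By \eqref{eq:good}, the gradient terms and the right hand side vanish in the limit. We are left with
$$
\iint_{\R^{n+1}}\big(\tfrac12f^2-\bar v(z_o)f\big)\partial_t\phi\dd x\dd t=0\qquad\text{for all }\phi\in C_0^\infty(\R^{n+1}).
$$
Hence $|f-\bar v(z_o)|$ is a.e.\ constant, so that $f$ takes only the values $v(z_o)$ and $2\bar v(z_o)-v(z_o)$. Since $f$ is nondecreasing and equals $v(z_o)$ for $t<0$, it has the form \eqref{eq:step}.
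\end{proof}

It remains to show that the position of the step does not depend on the sequence.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
(i) Let $z_o$ satisfy \eqref{eq:good}. If $\gamma=0$, every blow-up equals $v(z_o)$ and we are done. Let $\gamma>0$ and
$$
\theta(r)=\frac{\mu(Q_r(z_o))}{|B_r|}.
$$
If $v^{r_j}$ converges to the function \eqref{eq:step}, then by Lemma~\ref{lem:basic}\,(iii) the measures $\mu^{r_j}$ converge weakly to $\gamma\dd x\otimes\delta_\tau$, or to zero if $\tau=\infty$. Consequently,
\begin{equation}\label{eq:theta}
\theta(\rho r_j)\to\gamma\quad\text{if }\rho^p>\tau,\qquad\qquad\theta(\rho r_j)\to0\quad\text{if }\rho^p<\tau .
\end{equation}
We claim that there is $r_o>0$ such that
\begin{equation}\label{eq:doubling}
r\le r_o\ \text{ and }\ \theta(r)\ge\tfrac\gamma2\quad\Longrightarrow\quad\theta(2r)\ge\tfrac\gamma2 .
\end{equation}
Otherwise there are radii $r_j\to0$ with $\theta(r_j)\ge\frac\gamma2>\theta(2r_j)$. Take a blow-up along a subsequence. By \eqref{eq:theta}, the first inequality forces $\tau\le1$. Then $\theta(2r_j)\to\gamma$, which contradicts the second.

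Suppose that some blow-up has $\tau<\infty$. By \eqref{eq:theta} there are arbitrarily small radii with $\theta\ge\frac\gamma2$. Doubling them repeatedly by \eqref{eq:doubling}, we find such a radius in $(\frac s2,s]$ for every $s\le r_o$. Therefore $\theta(s)\ge2^{-n-1}\gamma$ for all $s\le r_o$, and \eqref{eq:theta} shows that every blow-up has $\tau=0$. Thus either all blow-ups have $\tau=\infty$ or all have $\tau=0$. In both cases $v^r$ converges as $r\to0$ and \eqref{eq:traces} holds. By Lemma~\ref{lem:good}, this proves (i).

(ii) Let $a<b$ be rational, let $C\subset U$ be compact, and let $k\in\N$ be so large that $Q_{1/k}(z)\Subset U$ for $z\in C$. Denote by $G$ the compact set of all $z\in C$ with
$$
\fint_{Q_r^+(z)}v\dd x\dd t\ge b\quad\text{and}\quad\fint_{Q_r^-(z)}(v-a)_+\dd x\dd t\le2^{-n-p-1}(b-a)
$$
for every $r\le\frac1k$. Countably many sets of this type cover $J_v$. Suppose that $z=(x,t)$ and $z'=(y,s)$ belong to $G$, with $t-s=r^p$ for some $0<r\le\frac1{2k}$, and $|x-y|\le r$. Then $Q_r^+(z')\subset Q_{2r}^-(z)$, and we obtain the contradiction
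$$
\fint_{Q_{2r}^-(z)}(v-a)_+\dd x\dd t\ge2^{-n-p}\fint_{Q_r^+(z')}(v-a)\dd x\dd t\ge2^{-n-p}(b-a).
$$
Hence every compact subset of $G$ of $d_p$-diameter at most $\frac1{2k}$ is a flat graph.

(iii) At every point where \eqref{eq:traces} holds, Lemma~\ref{lem:basic}\,(iii) applied to $v^r$ gives
\begin{equation}\label{eq:jump-density}
\lim_{r\to0}\frac{\mu(Q_r(z))}{|B_r|}=v^+(z)-v(z).
\end{equation}
By Lemma~\ref{lem:null}\,(i) and \eqref{eq:density-upper}, $\mu$ vanishes on $\Pn$-null sets. By (i) and \eqref{eq:jump-density}, we have $\Theta(\mu,\cdot)=0$ at $\Pn$-a.e.\ point of $S\setminus J_v$. Another application of \eqref{eq:density-upper} gives $\mu(S\setminus J_v)=0$.

Finally, let $\nu$ be the image of $\mu|_\Gamma$ under the projection onto $A$. It is absolutely continuous. For $z=(x,h(x))\in\Gamma$, flatness gives $\nu(B_r(x))=\mu(Q_r(z)\cap\Gamma)$. By \eqref{eq:density-null}, $\mu(Q_r(z)\setminus\Gamma)=o(r^n)$ for $\Pn$-a.e.\ $z\in\Gamma$. Thus \eqref{eq:jump-density} shows that the density of $\nu$ is $(v^+-v)(x,h(x))$ for a.e.\ $x\in A$.
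\end{proof}

\section{Decreasing sequences of supercaloric functions}\label{sec:convergence}

Let $v_j$, $\tilde v$ and $v$ be as in Theorem~\ref{thm:convergence}. By Lemma~\ref{lem:basic}, $v$ is supercaloric, $v=\tilde v$ a.e., and $v\le v_j$ everywhere for every $j$. In particular $v\le\tilde v$.

The next lemma contains the main step. If $\tilde v$ were large on a set of positive capacity on which the averages of $v$ are small, this set would produce a potential whose energy is too small for its mass.

\begin{lemma}\label{lem:small}
There is $\eps=\eps(n,p)\in(0,1)$ with the following property. Let $Q=B\times(t_1,t_2)\Subset\Omega_T$, where $B$ is a ball, and suppose that $v\ge m$ in $Q$. Let $F\subset Q$ be compact and $r_o>0$ be such that
\begin{equation}\label{eq:small-average}
Q_{r_o}(z)\subset Q\quad\text{and}\quad\fint_{Q_r(z)}(v-m)\dd x\dd t\le\eps\qquad\text{for all }z\in F,\ r\le r_o .
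\end{equation}
Then the set $S=F\cap\{\tilde v>m+1\}$ satisfies $\cv(S,\Omega_T)=0$.
\end{lemma}

\begin{proof}
In this proof, capacities and balayages are taken in $B_\infty$. By Lemma~\ref{lem:local} it suffices to show that the finite number $\kappa=\cv(S,B_\infty)$ is zero. Assume that $\kappa>0$.

\emph{Step 1: Approximating potentials.} Choose an open set $O$ with $S\subset O\Subset Q$ and $\cv(O,B_\infty)\le2\kappa$. The sets
$$
O_j=O\cap\{v_j>m+1\}\cap\big\{\dist(\cdot,F)<\tfrac1j\big\}
$$
are open, decrease in $j$ and contain $S$. Hence there are compact sets $C_j\subset O_j$ of capacity at least $\frac\kappa2$. For $i\ge j$, the set $C_j\cup\dots\cup C_i$ is contained in $O_j$. As $i\to\infty$, its balayage increases to a function which is decreasing in $j$. We replace $C_j$ by such a union with $i=i(j)$ large and pass to a subsequence. In this way we may assume that $w_j=\widehat R_{C_j}$ converges a.e.\ in $B_\infty$ to a function $w$. By Lemma~\ref{lem:balayage}, the Riesz measure $\mu_j$ of $w_j$ is supported in $C_j$, and
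\begin{equation}\label{eq:mass}
\frac{\kappa}{2c_o}\le\mu_j(C_j)\le2c_o\kappa .
\end{equation}

The function on $B_\infty$ which equals $0$ for $t\le t_1$, equals $\min\{v_j-m,1\}$ for $t_1<t\le t_2$, and equals $1$ for $t>t_2$ is lower semicontinuous. It is supercaloric, as one checks by comparison on the three time intervals in turn. It equals $1$ on $C_j$ and therefore majorizes $w_j$. It follows that
\begin{equation}\label{eq:w-below}
w_j=0\ \text{ for }t\le t_1,\qquad\qquad w\le v-m\ \text{ a.e.\ in }Q .
\end{equation}

\emph{Step 2: The limit has small energy.} Lemmas~\ref{lem:energy} and \ref{lem:identity}\,(i) give $\|w_j\|_{\V(B_\infty)}^p\le2c_o\kappa$. Thus $w_j\to w$ weakly in $\V(B_\infty)$. By Lemma~\ref{lem:basic}\,(iii), $w$ is a weak supersolution and $\mu_j\to\mu_w$ weakly. Hence $\mu_w$ is supported in $F$ and has mass at most $2c_o\kappa$. By \eqref{eq:small-average}, \eqref{eq:w-below} and Lemma~\ref{lem:identity}\,(ii), we have $\bar w\le c\,\eps$ a.e.\ with respect to $\mu_w$. Lemma~\ref{lem:energy} now yields
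\begin{equation}\label{eq:small-energy}
\|w\|_{\V(B_\infty)}^p\le c\,\eps\,\kappa .
\end{equation}
We also note that
\begin{equation}\label{eq:flux}
\iint_{B_\infty}\A(\nabla w_j)\cdot\nabla\phi\dd x\dd t\to\iint_{B_\infty}\A(\nabla w)\cdot\nabla\phi\dd x\dd t
\end{equation}
for every $\phi\in\V(B_\infty)$. For $\phi\in C_0^\infty(B_\infty)$ this follows from \eqref{eq:riesz} and the convergence of $w_j$ and $\mu_j$. The general case follows by density, since $\A(\nabla w_j)$ is bounded in $L^{p'}$.

\emph{Step 3: Comparison of mass and energy.} As $C_1\cup\dots\cup C_i\subset O$, there is $\varphi_i\in C_0^\infty(B\times\R)$ with $\varphi_i\ge\chi_{C_1\cup\dots\cup C_i}$ and $\|\varphi_i\|_{\W(B_\infty)}\le3\kappa$. Along a subsequence, $\varphi_i\to\varphi$ weakly in $\V(B_\infty)$ and $\partial_t\varphi_i\to\Xi$ weakly in $\V'(B_\infty)$, where
$$
\|\varphi\|_{\V(B_\infty)}^p\le3\kappa,\qquad\|\Xi\|_{\V'(B_\infty)}^{p'}\le3\kappa .
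$$
Since $w_j$ vanishes near $t=0$, we may test its equation with $\varphi_i$. For $i\ge j$ this gives
$$
\mu_j(C_j)\le\int\varphi_i\dd\mu_j=-\langle\partial_t\varphi_i,w_j\rangle+\iint_{B_\infty}\A(\nabla w_j)\cdot\nabla\varphi_i\dd x\dd t .
$$
We first let $i\to\infty$ and then $j\to\infty$. By \eqref{eq:mass}, \eqref{eq:flux} and \eqref{eq:small-energy},
$$
\frac\kappa{2c_o}\le-\langle\Xi,w\rangle+\iint_{B_\infty}\A(\nabla w)\cdot\nabla\varphi\dd x\dd t\le c\,\big(\eps^{\frac1p}+\eps^{\frac1{p'}}\big)\kappa .
$$
This is impossible if $\eps$ is small enough in terms of $n$ and $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convergence}]
Let $L$ be the set of Lebesgue points of $v$. By Theorem~\ref{thm:structure}\,(i) and \eqref{eq:MS}, the set $\Omega_T\setminus(L\cup J_v)$ has zero capacity. It therefore suffices to show that $L\cap\{\tilde v>v+\delta\}$ has zero capacity for every $\delta>0$.

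The transformation $v\mapsto\delta^{-1}v(x,\delta^{2-p}t)$ preserves supercaloric functions and their Lebesgue points. A dilation in time multiplies each term of $\|\cdot\|_\W$ by a constant, so it also preserves sets of zero capacity. Hence we may take $\delta=1$.

Let $z\in L$ with $\tilde v(z)>v(z)+1$, and choose a rational $m\in(v(z)-\eps,v(z))$, with $\eps$ from Lemma~\ref{lem:small}. By lower semicontinuity, $z$ lies in a cylinder $Q=B\times(t_1,t_2)\Subset\Omega_T$ with rational parameters on which $v>m$. Since $z$ is a Lebesgue point, for some $k\in\N$ it belongs to the compact set
$$
F=\bigg\{z'\in Q:\ Q_{1/k}(z')\subset Q,\ \fint_{Q_r(z')}(v-m)\dd x\dd t\le\eps\ \text{ for all }r\le\tfrac1k\bigg\}.
$$
Moreover, $\tilde v(z)>m+1$. There are only countably many triples $(m,Q,k)$, and Lemma~\ref{lem:small} applies to each of them.
\end{proof}

\section{Removability}\label{sec:removability}

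\begin{definition}
A set $N\subset\Omega_T$ is \emph{negligible} if there are flat graphs $\Gamma_i$, $i\in\N$, with $\cv(N\setminus\bigcup_i\Gamma_i,\Omega_T)=0$.
\end{definition}

Subsets and countable unions of negligible sets are negligible. By Theorem~\ref{thm:structure}\,(ii), the set $\{v<\tilde v\}$ in Theorem~\ref{thm:convergence} is negligible.

\subsection{Balayage up to negligible sets}

Fix a compact set $K\subset\Omega_T$. For a bounded function $\psi\colon K\to\R$, let $\mathcal U(\psi)$ be the class of bounded nonnegative supercaloric functions $w$ in $\Omega_T$ for which $\{z\in K:w(z)<\psi(z)\}$ is negligible. We denote by $\langle w\rangle$ the mean value of $w$ over $\Omega_T$.

\begin{lemma}\label{lem:R}
The class $\mathcal U(\psi)$ has a smallest element $\Red\psi$. Moreover:
\begin{enumerate}[(i)]
\item If $\psi_1\le\psi_2+a$ outside a negligible set, with $a\ge0$, then $\Red\psi_1\le\Red\psi_2+a$.
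\item If $\psi_i$ increases pointwise to a bounded function $\psi$, then $\Red\psi_i$ increases pointwise to $\Red\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class $\mathcal U(\psi)$ contains all large constants and is closed under minima. Thus it contains a decreasing sequence $(w_j)$ along which the mean values tend to their infimum over $\mathcal U(\psi)$. Let $w=(\lim_jw_j)_*$. By Theorem~\ref{thm:convergence}, $w=\lim_jw_j$ outside a negligible set, so $w\in\mathcal U(\psi)$. Since this equality also holds a.e., $w$ minimizes the mean value. For every $w'\in\mathcal U(\psi)$ we get $\langle\min\{w,w'\}\rangle\ge\langle w\rangle$. Hence $w\le w'$ a.e., and thus everywhere.

Property (i) holds because $\Red\psi_2+a\in\mathcal U(\psi_1)$. In (ii), the increasing limit of $\Red\psi_i$ lies below $\Red\psi$ and belongs to $\mathcal U(\psi)$.
\end{proof}

The inequality $\Red\psi\ge\psi$ may fail on a negligible part of $K$. When it does not, $\Red\psi$ is continuous.

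\begin{lemma}\label{lem:continuous}
Let $\psi\in C(K)$ and suppose that $u=\Red\psi$ satisfies $u\ge\psi$ everywhere on $K$. Then $u\in C(\overline{\Omega_T})$, $u=0$ on $\partial_p\Omega_T$, and $u$ is a weak solution in $\Omega_T\setminus K$.
\end{lemma}

\begin{proof}
Let $\Psi\ge0$ be a continuous extension of $\psi_+$ to $\R^{n+1}$, let $0<d<\dist(K,\partial\Omega_T)$, and put $\Psi_i=\big(1-\frac id\dist(\cdot,K)\big)_+\Psi$. These functions decrease to $\psi_+\chi_K$. Let $u_i$ be the solution of the obstacle problem in $\Omega_T$ with obstacle $\Psi_i$, given by Lemma~\ref{lem:obstacle}. Since $u_i\in\mathcal U(\psi)$, we have $u\le u_i$.

For $\delta>0$, the open sets $\{u+\delta>\Psi_i\}$ increase and cover the compact support of $\Psi_1$. Thus $u+\delta\ge\Psi_i$ in $\Omega_T$ for large $i$, and minimality gives $u_i\le u+\delta$. We have shown that $u_i\to u$ uniformly. Each $u_i$ is continuous in $\overline{\Omega_T}$, vanishes on $\partial_p\Omega_T$, and is a weak solution outside the support of $\Psi_i$. The claim follows from Lemma~\ref{lem:basic}\,(iii).
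\end{proof}

\subsection{Construction of continuous potentials}

We now modify a given obstacle so that the defect $\psi-\Red\psi$ becomes small, while $\langle\Red\psi\rangle$ hardly changes.

\begin{lemma}\label{lem:staircase}
Let $\psi\in C(K)$ and $\delta>0$ satisfy $\Red\psi\ge\psi-\delta$ on $K$. For every $\eta>0$ there is $\psi'\in C(K)$ with
$$
\psi-\delta-\eta\le\psi'\le\psi,\qquad\Red\psi'\ge\psi'-2\eta\ \text{ on }K,\qquad\langle\Red\psi'\rangle\ge\langle\Red\psi\rangle-2\eta .
$$
\end{lemma}

\begin{proof}
The function $f=\min\{\psi,\Red\psi\}$ is lower semicontinuous on $K$ and satisfies $\psi-\delta\le f\le\psi$. It equals $\psi$ outside a negligible set, so $\Red f=\Red\psi$. In particular, $\Red f\ge f$ everywhere on $K$.

Choose $g_i\in C(K)$ with $g_i\ge\psi-\delta$ which increase to $f$. By Lemma~\ref{lem:R}\,(ii), $\Red g_i$ increases to $\Red\psi$. Discarding finitely many terms, we may assume that $\langle\Red g_1\rangle\ge\langle\Red\psi\rangle-\eta$. For fixed $i$, the relatively open sets $\{z\in K:\Red g_k(z)>g_i(z)-\eta\}$ increase in $k$. They cover $K$, because $\Red\psi\ge f\ge g_i$. By compactness we can pass to a subsequence, keeping $g_1$, such that
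\begin{equation}\label{eq:interlace}
\Red g_{i+1}\ge g_i-\eta\quad\text{on }K\qquad\text{for every }i\in\N .
\end{equation}
We define
$$
\psi'=\sup_{i\ge1}\,(g_i-i\eta).
$$
Since $g_i\le g_1+\delta$, only the indices $i\le1+\delta/\eta$ are needed in the supremum. Hence $\psi'$ is continuous, and $\psi-\delta-\eta\le g_1-\eta\le\psi'\le\psi$. By Lemma~\ref{lem:R}\,(i) and \eqref{eq:interlace}, for every $i$ we have
$$
\Red\psi'\ge\Red g_{i+1}-(i+1)\eta\ge(g_i-i\eta)-2\eta\qquad\text{on }K .
$$
Taking the supremum over $i$ gives $\Red\psi'\ge\psi'-2\eta$ on $K$. Finally, $\Red\psi'\ge\Red g_1-\eta$ in $\Omega_T$, which gives the bound for the mean value.
\end{proof}

\begin{proposition}\label{prop:potential}
If the compact set $K\subset\Omega_T$ is not negligible, then there is a supercaloric function $u\in C(\overline{\Omega_T})$, $u\not\equiv0$, which vanishes on $\partial_p\Omega_T$ and is a weak solution in $\Omega_T\setminus K$.
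\end{proposition}

\begin{proof}
Since $K$ is not negligible, $\Red1\ge1$ at some point. By lower semicontinuity, $\eta:=\frac14\langle\Red1\rangle>0$. We start from $\psi_0=1$ and $\delta_0=1$ and apply Lemma~\ref{lem:staircase} repeatedly, with parameter $\eta_k=2^{-k}\eta$ in step $k\ge1$. Writing $\delta_k=2\eta_k$, we obtain $\psi_k\in C(K)$ with
$$
|\psi_k-\psi_{k-1}|\le\delta_{k-1}+\eta_k,\qquad\Red\psi_k\ge\psi_k-\delta_k\ \text{ on }K,\qquad\langle\Red\psi_k\rangle\ge\langle\Red1\rangle-2\eta .
$$
Thus $\psi_k$ converges uniformly to some $\psi\in C(K)$. By Lemma~\ref{lem:R}\,(i), $\Red\psi_k$ converges uniformly to $u=\Red\psi$. Hence $u\ge\psi$ on $K$ and $\langle u\rangle\ge2\eta>0$. Lemma~\ref{lem:continuous} gives the remaining properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Flat graphs have finite $\Pn$-measure, so (iii) implies (ii).

Assume (ii), and let $u\in C(\Omega_T)$ be a weak solution in $\Omega_T\setminus E$. Fix a cylinder $Q\Subset\Omega_T$ over a ball, and let $v$ solve the obstacle problem in $Q$ with obstacle $u$. By Lemma~\ref{lem:obstacle}, $\mu_v$ is concentrated on $E\cap Q$. Since $v$ is continuous, Lemma~\ref{lem:null}\,(i) and \eqref{eq:density-upper} show that $\mu_v$ vanishes on sets of finite $\Pn$-measure, and thus on $S\cap Q$. By Lemma~\ref{lem:null}\,(ii) it also vanishes on $(E\setminus S)\cap Q$. Therefore $v$ is a weak solution in $Q$. The same holds for the solution $w$ of the obstacle problem with obstacle $-u$. Now $-w\le u\le v$, and the continuous weak solutions $v$ and $-w$ agree on $\partial_pQ$. By the comparison principle, $u=v$ in $Q$. As $Q$ was arbitrary, (i) follows.

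Finally, suppose that (iii) fails. Since $E$ is $\sigma$-compact, it has a compact subset $K$ that is not negligible. The function $u$ from Proposition~\ref{prop:potential} is continuous, and it is a weak solution in $\Omega_T\setminus E$. If it were a weak solution in $\Omega_T$, it would vanish identically by the comparison principle. Hence (i) fails.
\end{proof}

\section{Capacity in the critical dimension}\label{sec:critical}

We first show that flat graphs, like time slices, are detected by the capacity.

\begin{lemma}\label{lem:graph}
Let $\Gamma=\{(x,h(x)):x\in A\}\subset\Omega_T$ be a flat graph with $|A|>0$. Then $\cv(\Gamma,\Omega_T)>0$.
\end{lemma}

\begin{proof}
Let $d(x)=\dist(x,A)$ and consider the locally Lipschitz functions
$$
h^+(x)=\min_{y\in A}\big(h(y)+2^p|x-y|^p\big),\qquad h^-(x)=\max_{y\in A}\big(h(y)-2^p|x-y|^p\big).
$$
Both agree with $h$ on $A$. For $y,y'\in A$ and $x\in\R^n$, flatness gives
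\begin{equation}\label{eq:flat}
|h(y)-h(y')|\le2^{p-1}\big(|x-y|^p+|x-y'|^p\big).
\end{equation}
This implies $h^+-h^-\ge d^p$. Let $y$ be extremal for $h^\pm(x)$, and let $y'\in A$ be nearest to $x$. Comparing the values at $y$ and $y'$ and using \eqref{eq:flat}, we find $|x-y|^p\le3d(x)^p$. Hence $|\nabla h^\pm|\le c\,d^{p-1}$ a.e.

For $\delta>0$ we put $\ell=h^+-h^-+\delta$ and
$$
G(x,t)=\min\bigg\{1,\frac{(t-h^-(x))_+}{\ell(x)}\bigg\}.
$$
Then $\partial_tG\ge0$, and for a.e.\ $x$ we have
$$
\int_\R|\nabla G(x,t)|^p\dd t\le c\,d(x)^{p(p-1)}\ell(x)^{1-p}\le c .
$$
Fix $\zeta\in C_0^\infty(\Omega,[0,1])$ with $\zeta=1$ on $A$. The functions $g=\zeta G$ are bounded in $\V(\Omega_T)$ independently of $\delta$. Let $\varphi\in C_0^\infty(\Omega\times\R)$ with $\varphi\ge\chi_\Gamma$. For small $\delta$, an integration by parts in time gives
\begin{align*}
\int_A\fint_{h(x)}^{h(x)+\delta}\varphi\dd t\dd x&\le\iint_{\Omega_T}\varphi\,\partial_tg\dd x\dd t\\
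&\le\int_\Omega\varphi(x,T)\dd x+\|\partial_t\varphi\|_{\V'(\Omega_T)}\|g\|_{\V(\Omega_T)} .
\end{align*}
Letting $\delta\to0$, we obtain
$$
|A|\le C\Big(\|\varphi\|_{\W(\Omega_T)}^{1/2}+\|\varphi\|_{\W(\Omega_T)}^{1/p'}\Big)
$$
with $C$ independent of $\varphi$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Suppose that $\cv(E,\Omega_T)=0$, and let $G\supset E$ be a Borel subset of $\Omega_T$ of zero capacity. If $\Gamma$ is a flat graph, then every compact subset of $G\cap\Gamma$ is a flat graph of zero capacity. By Lemma~\ref{lem:graph} it is $\Pn$-null, and inner regularity gives $\Pn(G\cap\Gamma)=0$.

Conversely, suppose that $\Pn(E\cap\Gamma)=0$ for every flat graph $\Gamma$. The set $E$ lies in a Borel subset of $\Omega_T$ of $\sigma$-finite measure. This Borel set is the union of a $\Pn$-null set and countably many compact sets of finite measure. The null set has zero capacity by \eqref{eq:MS}, and the compact sets are negligible by the equivalence of (ii) and (iii) in Theorem~\ref{thm:main}. Hence $E\setminus\bigcup_i\Gamma_i$ has zero capacity for suitable flat graphs $\Gamma_i$. By assumption and \eqref{eq:MS}, so does each $E\cap\Gamma_i$. Thus $\cv(E,\Omega_T)=0$.

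Now let $E$ be relatively closed. If it has zero capacity, it is removable for bounded weak solutions by \cite[Corollary 7.3]{MS}. Otherwise it contains a compact set $K$ of positive capacity. By Lemma~\ref{lem:balayage}, $\widehat R_K$ is a bounded weak solution in $\Omega_T\setminus E$ whose Riesz measure in $\Omega_T$ is not zero. Since $E$ has Lebesgue measure zero, this function does not agree a.e.\ in $\Omega_T\setminus E$ with a weak solution in $\Omega_T$.
\end{proof}

\begin{remark}\label{rem:example}
Flat graphs cannot be replaced by time slices in Theorems~\ref{thm:main} and \ref{thm:critical}. Let $A_1\subset[0,1]$ be closed, nowhere dense and of positive measure. For $s\in A_1$, let $h(s)$ be the sum of $|I|^p$ over all components $I$ of $[0,1]\setminus A_1$ to the left of $s$. Then $0<h(s')-h(s)\le(s'-s)^p$ whenever $s<s'$. Therefore
$$
\Gamma=\big\{(x,h(x_1)):x\in A_1\times[0,1]^{n-1}\big\}
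$$
is a flat graph of positive $\Pn$-measure that meets every time slice in a $\Pn$-null set. After a translation and a $d_p$-dilation it lies in $\Omega_T$. It is removable for continuous solutions. By Theorem~\ref{thm:critical}, it still has positive capacity after the removal of countably many time slices.
\end{remark}

\end{document}
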